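\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,algorithm,algorithmic,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\OPT}{OPT}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\tilde O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\Flin}{F^{\mathrm{lin}}}

\title{Fewer Rounds of Access to Data: Acceleration and Path Following for Maximum Matching in Small Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many rounds of adaptive access to the edges are needed to find a $(1-\epsilon)$-approximate maximum weight matching in a nonbipartite graph on $n$ vertices. Ahn and Guha showed that $O(p/\epsilon)$ rounds of linear sketching suffice with about $n^{1+1/p}$ space. We improve each of the two factors.

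First, $O(\epsilon^{-1}\log p)$ rounds suffice in the same space, also for $b$--matching. This gives $O(\epsilon^{-1}\log\log n)$ passes over a dynamic stream in near linear space, and the dependence on $n$ is optimal. Second, the factor $1/\epsilon$ is not inherent: $\epsilon^{-1/2}\polylog n$ rounds suffice with $n\poly(\log n,1/\epsilon)$ space. To our knowledge no bound sublinear in $1/\epsilon$ was known in this space, even for unweighted bipartite graphs in insertion-only streams. The first algorithm is an accelerated gradient method whose gradients are found by sampling vertices. The second follows the central path of a new barrier, built from matrix entropy, which keeps the edges that were not sampled from being violated.
\end{abstract}

\section{Introduction}

When a graph is too large for one machine, its edges are read in rounds. Each round extracts a small summary, chosen after looking at the earlier ones, and the rounds are the expensive resource. For maximum weight matching, Lattanzi et al.~\cite{LMSV} obtained a constant approximation in $O(p)$ rounds and $n^{1+1/p}$ space. Ahn and Guha~\cite{AG} obtained a $(1-\epsilon)$-approximation in $O(p/\epsilon)$ rounds. Their algorithm has since been simplified~\cite{Assadi}, but it remains the best bound that is linear in $1/\epsilon$. Are both of its factors necessary?

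Let $G=(V,E)$ be a simple graph with integer weights $1\le w_e\le W$ and integer capacities $b_v\ge1$. Put $b(U)=\sum_{v\in U}b_v$ and $B=b(V)$; for ordinary matching all $b_v=1$. The maximum weight of a $b$--matching is
\begin{align*}
\beta^*=\max\ & \ip{w}{x} \tag{LP1}\label{lp}\\
& \textstyle\sum_{e\ni v}x_e\le b_v && \forall v\in V\\
& \textstyle\sum_{e\subseteq U}x_e\le \lfloor b(U)/2\rfloor && \forall U\subseteq V \text{ with } b(U)\text{ odd}\\
& x\ge0 .
\end{align*}
The feasible region $\cP$ is the convex hull of the $b$--matchings~\cite{Schrijver}. We write $\OPT(G')$ for the optimum in a subgraph $G'$.

Both factors have a simple explanation, clearest in~\cite{Assadi}. An edge of the optimum may begin with sampling probability about $1/n$, and a round can raise this probability by only $n^{1/p}$. Moreover a round is only guaranteed to raise it for an $\epsilon$ fraction of the optimum.

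\medskip\noindent{\bf The Model:}
A round returns a linear sketch of the indicator vector of the triples $(u,v,w_{uv})$. The sketch may depend on the earlier rounds. A round is one pass over a stream of insertions and deletions, or $O(1)$ rounds of MapReduce. The space is the total number of bits in all the sketches. We use two standard sketches~\cite{AGM}. A \emph{counter} sums a known function over the edges, with polylogarithmically many bits of precision. \emph{Sparse recovery} lists the edges that satisfy a known predicate, in space nearly linear in their number. Predicates may use shared random bits, which allows sampling. Central computation on the sketches is not charged, either in time or in scratch memory. The notation $\tO(\cdot)$ hides factors $\poly(\log(nBW),1/\epsilon)$, and $n$ exceeds an absolute constant.

\medskip\noindent{\bf Our Results:}
We first reduce $p$ to $\log p$ at no cost in $\epsilon$.

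\begin{theorem}\label{thm:one}
For $0<\epsilon\le\frac1{16}$ and $2\le p\le\log_2 n$, a $(1-\epsilon)$-approximate maximum weight $b$--matching in a nonbipartite graph can be found with high probability in $O(\epsilon^{-1}\log p)$ rounds and $\tO(n^{1+1/p})$ space.
\end{theorem}

With $p=\log_2n$ this is $O(\epsilon^{-1}\log\log n)$ rounds in $\tO(n)$ space. In that space any constant approximation needs $\Omega(\log\log n)$ passes over a dynamic stream~\cite{ABKNS}, so the dependence on $n$ is optimal. One might expect the remaining factor $1/\epsilon$ to be optimal too, since it is the length of the augmenting paths that must be found. It is not.

\begin{theorem}\label{thm:two}
For $0<\epsilon\le\frac1{16}$, a $(1-\epsilon)$-approximate maximum weight matching in a nonbipartite graph can be found with high probability in $\epsilon^{-1/2}\log^{O(1)}n$ rounds and $\tO(n)$ space.
\end{theorem}

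Theorem~\ref{thm:two} is the stronger bound once $\epsilon$ is below a fixed power of $1/\log n$. It does not cover $b$--matching, and the exponents hidden in its statement are large. Unlike~\cite{AG}, we do not claim near linear running time for either theorem. Both algorithms have the shape of Algorithm~\ref{alg:shape}.

\begin{algorithm}[H]
{\small\begin{algorithmic}[1]
\STATE Keep prices on the vertices. They define a fractional flow on all the edges, which is never stored.
\STATE In each iteration, recover the few edges that may carry large flow, and sample from the rest.
\STATE Solve a convex program on the stored edges and move the prices. Odd sets are imposed only on the edges of large flow.
\STATE Return the best matching among the stored edges.
\end{algorithmic}}
\caption{The common outline.\label{alg:shape}}
\end{algorithm}

\noindent{\bf Scales of Capacity:}
For Theorem~\ref{thm:one} we give each edge $\log p$ copies, each with capacity the square of the next larger one. Copies of larger capacity pay a larger fee. So an edge can be useful with capacity $c$ only after it has saturated its copy of capacity $c^2$, and only about $n/c^2$ edges can do that. Sampling vertices at a rate close to $c$ leaves about $n$ of these edges, and a maximum principle shows that the sample determines the prices at that scale. The resulting dual is smooth, and acceleration gives the rate $1/\epsilon$.

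\medskip\noindent{\bf A New Barrier:}
For Theorem~\ref{thm:two} we follow a central path in steps of relative size about $\sqrt\epsilon$. The danger is that a step computed on a sample violates many edges outside it. To prevent this we attach unit vectors to the vertices. The endpoints of a nearly tight edge must have nearby vectors, and an entropy term rewards spreading the vectors out. If a cheap move of the prices changed the slack of many disjoint nearly tight edges, we could use that move to spread the vectors further, contradicting optimality. So few edges are violated, and we can afford to lower their weights.

\medskip\noindent{\bf Related Work:}
In near linear space the algorithms of~\cite{AG,Assadi} take $O(\epsilon^{-1}\log n/\log\log n)$ passes; see also~\cite{AJJST} for bipartite graphs. Assadi et al.~\cite{ABKNS} obtained $O(\log\log n)$ passes for constant $\epsilon$, through reductions that are exponential in $1/\epsilon$. In insertion-only streams $O(\epsilon^{-2})$ passes suffice for bipartite graphs~\cite{ALT}. Chen~\cite{Chen} and Terao~\cite{Terao} recently extended this to general graphs, with an extra factor $\log\frac1\epsilon$ for weights. In that model Theorem~\ref{thm:one} is better when $1/\epsilon\gg\log\log n$, and their bounds are better for constant $\epsilon$. The best lower bound in $\epsilon$ is $\Omega(\log\frac1\epsilon)$ passes~\cite{AS,LNNS}, and we do not close this gap. An interior point method for exact bipartite matching in about $\sqrt{|E|}$ passes appears in~\cite{LSZZZ}.

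Several ingredients are borrowed. The layered dual is from~\cite{AG}, and accelerating a smoothed dual is due to Nesterov~\cite{Nesterov}. Vertex sampling with a doubly exponential schedule underlies~\cite{CLMMOS,GGKMR,ABKNS}. Confining the odd sets to a stored subgraph is also the approach of~\cite{Chen,Terao}. The idea of keeping interior point steps small in $\ell_\infty$, and paying by perturbing the instance, comes from the flow algorithms of M\k{a}dry~\cite{Madry} and Liu and Sidford~\cite{LiuS}. Barriers whose parameter is nearly linear in $n$ are central to~\cite{LeeS}, and matrix regularizers are used for sparsification in~\cite{ALO}. We also use unfolding~\cite{KLST,BDL}, proportional allocation~\cite{AZM} and matching composition~\cite{BCDLST}.

\medskip\noindent{\bf Roadmap:}
Section~\ref{sec:acc} proves Theorem~\ref{thm:one}, given a gradient oracle that is built in Section~\ref{sec:oracle}. Section~\ref{sec:path} proves Theorem~\ref{thm:two}, given three lemmas that are proved in Sections~\ref{sec:state}--\ref{sec:kernel}. The two proofs are independent and each has its own notation.

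\section{An Accelerated Algorithm for Weighted $b$--Matching}\label{sec:acc}

\subsection{The Framework}

Put $b_{uv}=\min\{b_u,b_v\}$, so that $w_eb_e\le\beta^*$. If $x\ge0$ satisfies the vertex constraints of \ref{lp}, then $\frac23x\in\cP$.

\begin{definition}
Let $L=\lceil\log_2W\rceil$ and $E_k=\{e:2^{k-1}<w_e\le2^k\}$ for $0\le k\le L$. For $x\in\mathbb R^E$, let $x(v)$, $x_k(v)$ and $x_{\ge k}(v)$ be the sum of $x$ over the edges at $v$ in $E$, in $E_k$ and in $\bigcup_{k'\ge k}E_{k'}$. A dual vector $y$ has an entry $y_{v,k}$ for each vertex and class. Put
\[
\bar y_{v,k}=2^{-k}\sum_{k'\le k}y_{v,k'},\qquad \|y\|^2=\sum_{v,k}b_v2^{-k}y_{v,k}^2,\qquad Z=\{z:0\le z_{v,k}\le2^k\}.
\]
The reduced weight of $uv\in E_k$ at $(t,y)$ is $g_{uv}=t\,2^{-k}w_{uv}-\bar y_{u,k}-\bar y_{v,k}$.
\end{definition}

Note that $0\le\bar z\le2$ for $z\in Z$. With $C$ a large constant, set
\begin{gather*}
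J=\lceil\log_2p\rceil,\qquad T=\lceil50(J+1)/\epsilon\rceil,\qquad \Lambda=12(J+1),\qquad \lambda=C\ln(nBW/\epsilon),\\
\Gamma=2\epsilon^{-3}n^{1/p},\qquad c_j=\Gamma^{-2^{j-1}}\ \ (j\ge1),\qquad o_j=22(J+1-j).
\end{gather*}
The $c_j$ are the capacities and the $o_j$ are the fees. We have $c_{j+1}=c_j^2$ and $c_{J+1}\le1/n$. Let $h(r)=\int_{-\infty}^r\min\{1,\exp(\lambda s)\}\,ds$.

\begin{definition}
For $1\le j\le J$ and $0\le k\le L$, define
\begin{align*}
\Psi_{j,k}(g)&=\min_{\phi\in\mathbb R^V}\ \tfrac12\sum_vb_v\phi_v^2+c_j\sum_{uv\in E_k}b_{uv}\,h(g_{uv}-o_j-\phi_u-\phi_v),\\
\Psi_0(g)&=\max_{x\in\cP}\ \sum_k2^k\Big(\sum_{e\in E_k}(g_e-o_0)x_e-\tfrac12\sum_vx_k(v)^2/b_v\Big),\\
F_t(y)&=\sum_{v,k}b_vy_{v,k}+\Psi_0(g)+\sum_{j,k}2^k\Psi_{j,k}(g).
\end{align*}
Let $\phi^{j,k}$ be the minimizer in $\Psi_{j,k}$, and $x^{j,k}_{uv}=c_jb_{uv}h'(g_{uv}-o_j-\phi^{j,k}_u-\phi^{j,k}_v)$ for $uv\in E_k$. The \emph{light flow} is $\sum_{j,k}x^{j,k}$. The \emph{heavy flow} $x^0$ is a maximizer in $\Psi_0$. The \emph{flow} $x$ is their sum.
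\end{definition}

The functions $\Psi$ are convex, nonnegative and nondecreasing in $g$. Hence $F_t(y)$ is jointly convex in $(t,y)$. It has the subgradient $\ip wx$ in $t$ and $\gamma$ in $y$, where $\gamma_{v,k}=b_v-x_{\ge k}(v)$. For $t\le T$ and $y\ge0$ we have
\begin{equation}\label{eq:deg}
x^{j,k}(v)=b_v\phi^{j,k}_v,\qquad 0\le\phi_v^{j,k}\le T .
\end{equation}
The equation is the optimality condition. If $\phi^{j,k}_v>T$ then, as $g\le T$, every $h'$ at $v$ is below $\exp(-\lambda)$, and the equation gives $\phi^{j,k}_v<1$.

\begin{definition}
A point $(t,y)$ with $t\le T$ and $y\ge0$ is \emph{sparse} if, for all $0\le j\le J$, all $k$ and all $v$, at most $T/c_{j+1}$ edges $uv\in E_k$ have $b_v\le b_u$ and $g_{uv}>o_j-1$.
\end{definition}

\begin{lemma}\label{lem:oracle}{\rm(Proved in Section~\ref{sec:oracle}.)}
At a sparse point, three rounds and $\tO(n^{1+1/p})$ space give, with high probability:
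\begin{enumerate}[(i)]\itemsep0pt
\item the heavy flow, with its support;
\item vectors $\hat\phi^{j,k}$ with $\|\hat\phi^{j,k}-\phi^{j,k}\|_\infty\le1$, from which the light flow of any given edge can be computed within a factor $2$;
\item a vector $\hat\gamma$ with $|\ip{\gamma-\hat\gamma}{z-z'}|\le\epsilon\beta^*$ for all $z,z'\in Z$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[H]
{\small\begin{algorithmic}[1]
\STATE Set $y_0=z_0=0$.
\FOR{$t=1,\dots,T$}
\STATE Apply Lemma~\ref{lem:oracle} at $(t,q_t)$, where $q_t=y_{t-1}+z_{t-1}$. Let $x_t$ be the flow there.
\STATE Let $z_t$ minimize $\ip{\hat\gamma}{z}+\frac\Lambda2\|z-z_{t-1}\|^2$ over $Z$.
\STATE Set $(\xi_t)_{v,k}=2^k\max_j(\hat\phi^{j,k}_v-7)_+$ and $y_t=y_{t-1}+z_t+\xi_t$.
\ENDFOR
\STATE Let $\hat x_e$ be the average over $t$ of the estimated light flows. In one more round, sample each edge with probability $p_e=\min\{1,C\lambda\epsilon^{-3}\hat x_e/b_e\}$.
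\STATE Return the best $b$--matching on the sample and the supports of the heavy flows.
\end{algorithmic}}
\caption{The algorithm for Theorem~\ref{thm:one}.\label{alg:acc}}
\end{algorithm}

\subsection{Proof of Theorem~\ref{thm:one}}

\noindent{\bf Every query is sparse.}
The condition for $j=J$ holds since $c_{J+1}\le1/n$. For $t=1$ we have $g\le1$ and there is nothing to prove. Let $t>1$ and $j<J$, and let $uv\in E_k$ have $g_{uv}>o_j-1$ at $(t,q_t)$. Write $g^-$ and $\phi^-$ for the reduced weights and for $\phi^{j+1,k}$ at the previous query. We have $q_t-q_{t-1}=2z_{t-1}-z_{t-2}+\xi_{t-1}$ and $2^{-k}(\xi_{t-1})_{v,k}\ge\phi^-_v-8$. Therefore
\[
g_{uv}\le g^-_{uv}+5-(\phi^-_u-8)-(\phi^-_v-8).
\]
So $g^-_{uv}-\phi^-_u-\phi^-_v>o_j-22=o_{j+1}$, and the edge had $x^{j+1,k}_{uv}=c_{j+1}b_{uv}$ at the previous query. By~\eqref{eq:deg}, at most $T/c_{j+1}$ such edges at $v$ have $b_v\le b_u$.

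\medskip\noindent{\bf One step.}
Suppose every $g_{uv}$ with $uv\in E_k$ is lowered by $\delta_{u,k}+\delta_{v,k}$. Substituting $\phi^{j,k}-\delta_{\cdot,k}$ for $\phi$ shows that $\Psi_{j,k}$ changes by at most
\begin{equation}\label{eq:smooth}
\sum_v\big(-x^{j,k}(v)\,\delta_{v,k}+\tfrac12b_v\delta_{v,k}^2\big).
\end{equation}
The objective in $\Psi_0$ is at most $\Psi_0(g)-\frac12\sum_{v,k}2^k(x_k(v)-x^0_k(v))^2/b_v$ on $\cP$, by the optimality of $x^0$. Hence $\Psi_0$ changes by at most $\sum_{v,k}2^k(-x^0_k(v)\delta_{v,k}+\frac12b_v\delta_{v,k}^2)$.

Apply this with $\delta=\bar\Delta$, where $\Delta=z_t-z_{t-1}$. The sequence $2^{k/2}\bar\Delta_{v,k}$ is the convolution of $2^{-k/2}\Delta_{v,k}$ with $(2^{-i/2})_{i\ge0}$. So $\sum_{v,k}2^kb_v\bar\Delta_{v,k}^2\le12\|\Delta\|^2$, and
\begin{equation}\label{eq:step}
F_t(q_t+\Delta)\le F_t(q_t)+\ip\gamma\Delta+\tfrac\Lambda2\|\Delta\|^2 .
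\end{equation}
The same bound holds for $F_t(y_t)=F_t(q_t+\Delta+\xi_t)$. Indeed, suppose $a=2^{-k}(\xi_t)_{v,k}$ is positive. By monotonicity we may ignore this entry in every $\Psi$ except the $\Psi_{j,k}$ that attains the maximum defining it. There we add $a$ to $\delta_{v,k}$ in~\eqref{eq:smooth}. Including the linear term of $F_t$, the bound changes by $2^kb_va\,(1-\phi^{j,k}_v+\bar\Delta_{v,k}+a/2)$. This is negative, because $\phi_v^{j,k}\ge a+6$ and $\bar\Delta\le2$.

Convexity gives $F_{t-1}(y_{t-1})\ge F_t(q_t)-\ip w{x_t}-\ip\gamma{z_{t-1}}$. Combining this with~\eqref{eq:step}, and then using the optimality of $z_t$ and Lemma~\ref{lem:oracle}(iii), we get for every $z\in Z$
\begin{align*}
F_t(y_t)-F_{t-1}(y_{t-1})&\le\ip w{x_t}+\ip\gamma{z_t}+\tfrac\Lambda2\|z_t-z_{t-1}\|^2\\
&\le\ip w{x_t}+\ip\gamma z+\tfrac\Lambda2\big(\|z-z_{t-1}\|^2-\|z-z_t\|^2\big)+\epsilon\beta^* .
\end{align*}

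\noindent{\bf Summing the steps.}
Taking $\phi=0$ shows $F_0(0)\le1\le\beta^*$. Substituting an optimal $b$--matching in $\Psi_0$ shows $F_T(y_T)\ge(T-2o_0-2)\beta^*$. Also $\|z\|^2\le\sum b_vz_{v,k}$ on $Z$. So $x^{\rm av}=\frac1T\sum_tx_t$ satisfies
\[
\ip w{x^{\rm av}}+\sum_{v,k}z_{v,k}\big((1+\epsilon)b_v-x^{\rm av}_{\ge k}(v)\big)\ge(1-2\epsilon)\beta^*\qquad\text{for all }z\in Z .
\]
At each vertex $v$, mark flow of $x^{\rm av}$ for removal, lightest class first, until at most $(1+\epsilon)b_v$ is unmarked. The amount marked in class $k$ is at most $(x^{\rm av}_{\ge k}(v)-(1+\epsilon)b_v)_+$. Choose $z_{v,k}=2^k$ where this quantity is positive and $0$ elsewhere. We see that removing the marked flow leaves $x\le x^{\rm av}$ with $x(v)\le(1+\epsilon)b_v$ and $\ip wx\ge(1-2\epsilon)\beta^*$.

\medskip\noindent{\bf Rounding.}
Write $x=x^H+x^L$, where $x^H$ and $x^L$ are nonnegative and are at most the average heavy and light flows. Then $x^H\in\cP$ and $x^L_e\le2b_e/\Gamma$. Let $\tilde x_e=x^L_e/p_e$ on the sampled edges and $0$ elsewhere. If $p_e<1$ then $\tilde x_e\le2\epsilon^3b_e/(C\lambda)$, and in all cases $\tilde x_e\le\epsilon^3b_e$. By Chernoff bounds, with high probability $x'=x^H+\tilde x$ has $x'(v)\le(1+2\epsilon)b_v$ for all $v$, and weight at least $(1-3\epsilon)\beta^*$.

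An odd set with $b(U)\le1/\epsilon$ contains at most $\epsilon^3|U|\,b(U)\le\epsilon$ of $\tilde x$. For $b(U)>1/\epsilon$ the vertex constraints imply the constraint for $U$ up to a factor $1+2\epsilon$. So $x'/(1+2\epsilon)^2\in\cP$, and the stored edges contain a $b$--matching of weight $(1-7\epsilon)\beta^*$. By~\eqref{eq:deg} the last sample has $\tO(n)$ edges. There are $3T+1$ rounds. Rescaling $\epsilon$ completes the proof.\qed

\section{A Path Following Algorithm for Weighted Matching}\label{sec:path}

\subsection{The Framework}

In this section all $b_v=1$. The main work is an additive guarantee.

\begin{theorem}\label{thm:add}
Suppose we are given integers $\sigma_v\ge\max_{e\ni v}w_e$ whose sum $N$ exceeds an absolute constant. Let $\lambda=1000\ln N$ and $1/N\le\epsilon\le\lambda^{-20}$. In $O(\lambda^9/\sqrt\epsilon)$ rounds and $\tO(N)$ space we can find, with high probability in $N$, a subgraph $G'$ with $\OPT(G')\ge\beta^*-4\epsilon\lambda^2N$.
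\end{theorem}

Two reductions turn this into Theorem~\ref{thm:two}. The first is known. The second makes $N$ comparable to $\beta^*$.

\begin{lemma}[Matching composition~\cite{BCDLST}]\label{lem:comp}
Let $\epsilon\le\frac16$. For each $i\ge0$ let $M_i$ be a $(1-\epsilon)$-approximate maximum weight matching among the edges with weight in $[\epsilon^{1-i},\epsilon^{-2-i})$. Then $\bigcup_iM_i$ contains a matching of weight $(1-O(\epsilon))\beta^*$.
\end{lemma}

\begin{lemma}\label{lem:kernel}{\rm(Proved in Section~\ref{sec:kernel}.)}
Let $W\le n^5$. In $O(\log^2n)$ rounds and $nW\polylog n$ space we can find, with high probability, integers $r_v,\sigma_v\ge0$ and a set of edges $E_0$ such that the weights $w'_{uv}=w_{uv}-r_u-r_v$ satisfy:
\begin{enumerate}[(i)]\itemsep0pt
\item $w'_{uv}\le\min\{\sigma_u,\sigma_v\}$ for every edge, and $\sum_v\sigma_v=O(\beta^*\log n)$;
\item $\OPT_w(G')=\sum_vr_v+\OPT_{w'}(G')$ for every subgraph $G'$ that contains $E_0$.
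\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
If $\epsilon<1/n$, store the graph. Otherwise treat the ranges of Lemma~\ref{lem:comp} in parallel. In each range, scaling the weights and rounding them to integers at most $2\epsilon^{-4}$ loses a factor $1-\epsilon/2$. So we may assume $W\le2\epsilon^{-4}$.

Apply Lemma~\ref{lem:kernel} and ignore the edges with $w'\le0$. Then $N=O(\beta^*\log n)=\tO(n)$. Put $\epsilon'=\epsilon/\log^Cn$ for a large constant $C$. If $N\le\max\{\sqrt n,1/\epsilon'\}$, recover all of the at most $N^2$ remaining edges. Otherwise apply Theorem~\ref{thm:add} with $\epsilon'$. In both cases we obtain $G'$ with $\OPT_{w'}(G')\ge\OPT_{w'}(G)-\epsilon\beta^*/2$. Part (ii), applied to $G'\cup E_0$ and to $G$, gives $\OPT_w(G'\cup E_0)\ge(1-\epsilon/2)\beta^*$. Finally rescale $\epsilon$.
\end{proof}

\subsection{The Barrier}

We first unfold the weights.

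\begin{definition}\label{def:links}
A vertex $v$ has the \emph{units} $(v,1),\dots,(v,\sigma_v)$. An edge $e=uv$ has the $w_e$ \emph{links} $\{(u,i),(v,w_e+1-i)\}$, $1\le i\le w_e$.
\end{definition}

There are $N$ units and fewer than $N^2$ links. A matching of weight $\beta$ gives $\beta$ disjoint links, so $\beta^*\le N/2$. We write a link as $f=ab$, with its two units in a fixed order. Set
\[
\delta=\sqrt\epsilon,\qquad \rho=\delta/\lambda^8,\qquad \nu=\lambda^2N,\qquad c=\epsilon^5,\qquad \alpha=1/(10^4\lambda).
\]
The set of \emph{scales} is $\cN=\{\epsilon,2\epsilon,4\epsilon,\dots,\bar\eta\}$, where $\bar\eta$ is the first term that is at least $\delta/\alpha$. Thus $\bar\eta\le\frac12$ and $|\cN|\le\lambda/100$.

\begin{definition}
A \emph{point} $X$ consists of a price $y_a\in[0,1]$ for each unit and a matrix $Y^\eta$ for each scale. Each $Y^\eta$ is real, positive semidefinite, has unit diagonal, and is indexed by two copies $a^+,a^-$ of every unit. Let $\cX$ be the set of points. For a link $f=ab$ put $\ell^\eta_f=1-Y^\eta_{a^+b^-}\in[0,2]$. Let $S(Y)=\tr(Y\ln Y)$, which lies in $[0,2N\ln2N]$.
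\end{definition}

Let $\psi(t)=\exp(t)$ for $t\le0$ and $\psi(t)=1+t+t^2/2$ for $t\ge0$. Then $0<\psi''\le\psi'\le\psi$ and $\psi'=\psi''+t_+$. The penalty for a link with slack $s$ is
\[
\Phi(s,\ell)=c\sum_{\eta\in\cN}\psi(t^\eta),\qquad t^\eta=\lambda\big((\ell^\eta)^2-s/\eta-2^{-7}\big).
\]
We call the $t^\eta$ the \emph{exponents} and $-\partial_s\Phi$ the \emph{flow} of the link. The function $\Phi$ is convex, and it is strictly convex and decreasing in $s$. For every scale,
\begin{equation}\label{eq:flow}
c\,\psi'(t^\eta)/\eta\ \le\ -\partial_s\Phi\ \le\ (\lambda/\epsilon)\,\Phi .
\end{equation}
If all the exponents are negative, then $s>-\epsilon$.

A \emph{state} consists of a point $X$, a number $\theta$, a vector $\zeta$ on the units, a demand $\omega_f\le1$ for each link, and a set $H$ of links. The slack of $f=ab$ is $s_f(y)=y_a+y_b-\omega_f$, and we write $\Phi_f(X)=\Phi(s_f(y),\ell_f)$. Odd sets act only on $H$. Call $U\subseteq V$ \emph{small} if $|U|$ is odd and $3\le|U|\le1/\epsilon$. For $z\ge0$ on the small sets, put $z(e)=\sum_{U\supseteq e}z_U$ and $|z|=\sum_Uz_U\lfloor|U|/2\rfloor$, so that $\sum_ez(e)\le|z|/\epsilon$. Define the convex functions
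\begin{align*}
C_H(y)&=\sum_ay_a+\min\Big\{|z|:\ \sum_{f\in H,\ f\text{ a link of }e}(-s_f(y)-\epsilon)_+\le z(e)\ \ \forall e\Big\},\\
F(X)&=\theta\,C_H(y)+\ip\zeta y+\sum_\eta S(Y^\eta)+\sum_f\Phi_f(X).
\end{align*}
The vector $\zeta$ and the lowered demands perturb the instance. Let $P$ be the maximum of $\sum(1-\omega_f)$ over sets of disjoint links. We measure the perturbation by $Q=\|\zeta\|_1+2P/\epsilon$.

\begin{definition}
A state with $1\le\theta\le2/\epsilon$ is \emph{good} if
\begin{enumerate}[(g1)]\itemsep0pt
\item $F(X)\le\min_{\cX}F+2\epsilon^9N$;
\item $\Phi_f(X)\le c\epsilon^3$ for all $f\notin H$, so all exponents of these links are negative;
\item $Q\le\nu$.
\end{enumerate}
\end{definition}

The algorithm cannot evaluate $F$, so it uses a model. Let $\kappa_f=\Phi_f(X)+cN^{-5}$ at the current point $X$. For $f\notin H$ and any point $X'$, define
\begin{equation}\label{eq:cap}
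\hat\Phi_f(X')=\min_{\pi\ge0}\ \Phi\big(s_f(y')+\pi,\ \ell'_f\big)+\epsilon^{-2}\kappa_f\,\pi ,
\end{equation}
and let $\pi_f$ be the minimizer. This caps the flow of $f$ at $\epsilon^{-2}\kappa_f$. By~\eqref{eq:flow} the flow at $X$ is at most half of the cap. For $f\in H$ put $\hat\Phi_f=\Phi_f$ and $\pi_f=0$. We use three variants of $F$.
\begin{itemize}\itemsep0pt
\item $\hat F$ has each $\Phi_f$ replaced by $\hat\Phi_f$.
\item $\Flin$ has each $\Phi_f$ replaced by its linearization at $X$. Thus $\Flin\le\hat F\le F$, with equality at $X$.
\item $\tilde F$ is a sample of $\hat F$. Each $f\notin H$ is kept independently with probability $p_f=\min\{1,\epsilon^{-50}\kappa_f\}$, and then contributes $\hat\Phi_f/p_f$. For $f\in H$ put $p_f=1$.
\end{itemize}

\begin{algorithm}[H]
{\small\begin{algorithmic}[1]
\STATE Set $\theta=1$, $y=\mathbf 1$, $Y^\eta=I$, $\zeta=-\mathbf 1$, $\omega=\mathbf 1$ and $H=\emptyset$.
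\WHILE{$\theta<1/\epsilon$}
\STATE In one round, recover $H$ and the sample that defines $\tilde F$.\label{st:round}
\STATE Let $X'$ minimize $\tilde F+\rho\theta C_H$ over the points with $\|y'-y\|_\infty\le\delta$. Let $\zeta'$ be the Lagrange multiplier of this constraint.\label{st:solve}
\STATE Lower each $\omega_f$ by its value $\pi_f$ at $X'$. Set $X\leftarrow X'$, $\zeta\leftarrow\zeta+\zeta'$ and $\theta\leftarrow(1+\rho)\theta$.\label{st:clip}
\STATE Add to $H$ every link with $\Phi_f(X)>c\epsilon^3$.\label{st:add}
\ENDWHILE
\STATE Perform Step~\ref{st:round} once more. Return the graph $G'$ of the edges that have a recovered link.
\end{algorithmic}}
\caption{The algorithm for Theorem~\ref{thm:add}.\label{alg:path}}
\end{algorithm}

Steps~\ref{st:clip} and~\ref{st:add} are implicit. Given the earlier sketches, the values $\omega_f$ and $\kappa_f$ and membership in $H$ are functions of the two units of $f$. So Step~\ref{st:round} is a single sparse recovery. We need two lemmas; the second is the reason for the barrier.

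\begin{lemma}\label{lem:state}{\rm(Proved in Section~\ref{sec:state}.)}
In any state the following hold.
\begin{enumerate}[(a)]\itemsep0pt
\item If $s_f(y)\ge-\epsilon$ for all $f\notin H$, then $C_H(y)\ge\beta^*-P-\epsilon N/2$.
\item If the links of a subgraph $G'$ include $H$, there is a point $X^*$ with $C_H(y^*)\le\OPT(G')+\epsilon N$ and $\sum_\eta S(Y^{*\eta})\le\nu/100$. Every link of $G'$ has $\Phi_f(X^*)\le\epsilon^2$, and all but $N/\epsilon$ of them have $\Phi_f(X^*)\le c\lambda N^{-7}$.
\end{enumerate}
In a good state the following also hold.
\begin{enumerate}[(a)]\itemsep0pt\setcounter{enumi}{2}
\item $|C_H(y)-\beta^*|\le2\nu/\theta$ and $\sum_f\Phi_f(X)\le4\nu$.
\item $\Flin(X')\ge F(X)-\epsilon^2N$ for all $X'\in\cX$.
\item For $f\notin H$ we have $\hat\Phi_f\le5\epsilon^{-2}\kappa_f$ on $\cX$. With probability $1-\exp(-N)$, the sample has $N\epsilon^{-O(1)}$ links outside $H$, and $|\tilde F-\hat F|\le\epsilon^9N$ on all of $\cX$.
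\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:rigid}{\rm(Proved in Section~\ref{sec:rigid}.)}
In a good state let $X'$ be any point with $\|y'-y\|_\infty\le\delta$, and put $D=\hat F(X')-F(X)+2\epsilon^2N$. Then $D\ge0$, every $\pi_f$ at $X'$ is $O(\lambda\delta)$, and some set of $O(\lambda^5D)$ units meets every link with $\pi_f>0$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:add}}

The loop runs at most $2\ln(2/\epsilon)/\rho\le\lambda/(100\rho)$ times. We show by induction that every state is good, assuming the event in Lemma~\ref{lem:state}(e) in each round. Part (c) of that lemma then shows that Step~\ref{st:add} adds at most $4\nu/(c\epsilon^3)$ links each time, which gives the space bound.

In the initial state $F=\sum S+\sum\Phi_f\ge0$. At the initial point $S=0$ and all exponents are at most $-\lambda$. Also $Q=N$. So this state is good.

\medskip\noindent{\bf Conditions (g1) and (g2).}
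The constraint in Step~\ref{st:solve} is strictly feasible at $X$, so the multiplier exists. It has two properties: $X'$ minimizes $\tilde F+\rho\theta C_H+\ip{\zeta'}\cdot$ over all of $\cX$, and $\ip{\zeta'}{y'-y}=\delta\|\zeta'\|_1$. Hence $X'$ minimizes
\[
F^+=\hat F+\rho\theta C_H+\ip{\zeta'}\cdot
\]
up to $2\epsilon^9N$. After Step~\ref{st:clip}, the new function $F$ plus the constant $\sum_f\epsilon^{-2}\kappa_f\pi_f$ is at least $F^+$ everywhere, by~\eqref{eq:cap}, and equals $F^+$ at $X'$.

At that moment each $f\notin H$ has flow at most $\epsilon^{-2}\kappa_f\le2c\epsilon$. By~\eqref{eq:flow} its exponents are negative, so $s_f(y')>-\epsilon$. Therefore Step~\ref{st:add} leaves $C_H(y')$ unchanged, and it can only increase $C_H$ elsewhere. This proves (g1), and Step~\ref{st:add} enforces (g2).

\medskip\noindent{\bf Condition (g3).}
Index the states by $i$, and let $g_i=C_H(y)-\beta^*$ in state $i$. Compare the values of $\tilde F+\rho\theta C_H+\ip{\zeta'}\cdot$ at $X'$ and at $X$. With $D$ as in Lemma~\ref{lem:rigid}, this gives
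\[
\delta\|\zeta'\|_1+D\le\rho\theta_i(g_i-g_{i+1})+3\epsilon^2N .
\]
By Lemma~\ref{lem:rigid} the step increases $P$ by $O(\lambda^6\delta D)$. Since $\delta/\epsilon=1/\delta$,
\begin{equation}\label{eq:Q}
Q_{i+1}-Q_i\le\|\zeta'\|_1+O(\lambda^6D/\delta)\le O(\lambda^6/\delta)\big(\rho\theta_i(g_i-g_{i+1})+3\epsilon^2N\big).
\end{equation}
Suppose states $0,\dots,k-1$ are good. Lemma~\ref{lem:state}(c) gives $\theta_ig_i\le2\nu$ for $i<k$. Lemma~\ref{lem:state}(a) gives $-\theta_{k-1}g_k\le Q_k+N$. Summation by parts now yields
\[
\sum_{i<k}\theta_i(g_i-g_{i+1})=\theta_0g_0+\frac\rho{1+\rho}\sum_{0<i<k}\theta_ig_i-\theta_{k-1}g_k\le\lambda\nu+Q_k .
\]
Sum~\eqref{eq:Q} over $i<k$, using $\rho=\delta/\lambda^8$ and $k\le\lambda^9/\delta$. We obtain
\[
Q_k\le N+O(\lambda^{-2})(\lambda\nu+Q_k)+O(\lambda^{15}\epsilon N),
\]
and so $Q_k\le\nu$. This completes the induction.

\medskip\noindent{\bf The output.}
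In the last state $\theta\ge1/\epsilon$. Let $X^*$ be the point given by Lemma~\ref{lem:state}(b) for the output graph $G'$. We bound the terms $\hat\Phi_f(X^*)/p_f$ of $\tilde F(X^*)$. Since $p_f\ge cN^{-5}$, all but $N/\epsilon$ of them are at most $\lambda N^{-2}$. Each of the others is at most $\epsilon^2$, by part (b) if $p_f=1$ and by part (e) otherwise. So they sum to at most $N$, and
\[
\tilde F(X^*)\le\theta\OPT(G')+\ip\zeta{y^*}+\nu/2 .
\]
On the other hand, parts (e), (d) and (c) give
\[
\tilde F(X^*)\ge\Flin(X^*)-\epsilon^9N\ge F(X)-N\ge\theta\beta^*-2\nu+\ip\zeta y-N .
\]
As $|\ip\zeta{y^*-y}|\le\nu$, we conclude that $\OPT(G')\ge\beta^*-4\nu/\theta\ge\beta^*-4\epsilon\lambda^2N$.\qed

\section{Proof of Lemma~\ref{lem:oracle}}\label{sec:oracle}

We return to the notation of Section~\ref{sec:acc}. The heavy flow uses only edges with $g_e>o_0$. At a sparse point there are at most $n(L+1)T\Gamma$ of them. We recover them in the first round and solve $\Psi_0$, which gives (i).

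The pairs $(j,k)$ are handled in parallel. Fix one, and write $\phi=\phi^{j,k}$. Call $e\in E_k$ \emph{active} if $g_e>o_j-1$. Put
\[
\iota=\frac{\epsilon}{100\lambda J(L+1)T},\qquad K=\frac{C\lambda T}{\iota^2},\qquad \rho=\min\{1,Kc_j\}.
\]
Let $S$ contain each vertex independently with probability $\rho$. For $v\in V$, $r\in\mathbb R$ and $\psi\in\mathbb R^S$, define
\[
R_v(r;\psi)=r-\frac{c_j}{\rho\,b_v}\sum_{u\in S:\ uv\text{ active}}b_{uv}\,h'(g_{uv}-o_j-r-\psi_u).
\]
Consider $R_v(\phi_v;\phi)$. If $\rho<1$, the subtracted quantity is a sum of independent terms in $[0,1/K]$. By~\eqref{eq:deg} its mean is within $n\exp(-\lambda)$ of $\phi_v\le T$, because inactive edges have $h'\le\exp(-\lambda)$. So with high probability
\begin{equation}\label{eq:res}
|R_v(\phi_v;\phi)|\le\iota/3\qquad\text{for all }v\in V .
\end{equation}

\noindent{\bf First round.}
Recover the active edges inside $S$. Orient each edge away from an endpoint of smaller capacity. By sparsity, with high probability every vertex has $O(\min\{n,\rho T/c_{j+1}+\lambda\})$ outgoing active edges into $S$, and $|S|=O(\rho n+\lambda)$. Since $\rho^2/c_{j+1}\le K^2$, we store $\tO(n)$ edges.

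Let $\psi$ minimize $\frac12\sum_{v\in S}b_v\psi_v^2+\frac{c_j}\rho\sum b_{uv}h(g_{uv}-o_j-\psi_u-\psi_v)$, where the second sum is over the stored edges. Then $R_v(\psi_v;\psi)=0$ for $v\in S$. Let $m=\max_{v\in S}|\psi_v-\phi_v|$, and suppose $\psi_v=\phi_v+m$; the other sign is symmetric. Then $\psi_v+\psi_u\ge\phi_v+\phi_u$ for all $u\in S$. As $h'$ is nondecreasing, $0=R_v(\psi_v;\psi)\ge m+R_v(\phi_v;\phi)$. By~\eqref{eq:res}, $m\le\iota/3$.

\medskip\noindent{\bf Second round.}
For any $v\in V$, the same comparison gives $R_v(r;\psi)\ge\iota/6$ when $r\ge\phi_v+\iota/2$, and $R_v(r;\psi)\le-\iota/6$ when $r\le\phi_v-\iota/2$. Use counters to evaluate $R_v(\cdot\,;\psi)$ on a grid of spacing $\iota/2$ in $[-1,T+1]$. Let $\hat\phi_v$ be the first grid point with a nonnegative value. Then $|\hat\phi_v-\phi_v|\le\iota$. Since $\ln h'$ is $\lambda$-Lipschitz, using $\hat\phi$ in place of $\phi$ changes the flow on each edge by a factor in $\exp(\pm2\lambda\iota)$. This gives (ii).

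\medskip\noindent{\bf Third round.}
Use counters to sum the estimated flows at each vertex and class. Together with $x^0$, this defines $\hat\gamma$. By~\eqref{eq:deg}, $\frac2{3T}x^{j,k}\in\cP$, so $\ip w{x^{j,k}}\le\frac32T\beta^*$. An error on an edge $e\in E_k$ enters $\ip{\gamma-\hat\gamma}{z-z'}$ with a coefficient at most $4\cdot2^k\le8w_e$. The total error is therefore at most $8\cdot4\lambda\iota\cdot J(L+1)\cdot\frac32T\beta^*\le\epsilon\beta^*/2$. The rounding of the counters is negligible, and (iii) follows.\qed

\section{Proof of Lemma~\ref{lem:state}}\label{sec:state}

\noindent{\bf (a)}
Every link $f=ab$ satisfies $1\le y_a+y_b+(1-\omega_f)+\epsilon+(-s_f-\epsilon)_+$, and the last term vanishes outside $H$. Sum this over the $\beta^*\le N/2$ disjoint links of an optimal matching $M$. If $z$ attains $C_H(y)$, the last terms total at most $\sum_{e\in M}z(e)\le|z|$.

\medskip\noindent{\bf (b)}
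For integer weights the dual of \ref{lp} has an integral optimum, by the Cunningham--Marsh theorem~\cite{Schrijver}. So there are nonnegative integers $m_v,z_U$ with $m_u+m_v+z(uv)\ge w_{uv}$ on $G'$ and total cost $\OPT(G')$. For each odd $U$ with $|U|>1/\epsilon$, add $z_U/2$ to its vertices and set $z_U=0$. This keeps feasibility and raises the cost by at most $2\epsilon\OPT(G')\le\epsilon N$. Then truncate each $m_v$ at $\sigma_v$.

Let $y^*_{(v,i)}$ be the length of $[0,m_v]\cap[i-1,i]$. These values lie in $\{0,\frac12,1\}$. Over the links $ab$ of an edge $uv$ of $G'$, the deficits $(1-y^*_a-y^*_b)_+$ sum to $(w_{uv}-m_u-m_v)_+\le z(uv)$. This gives the bound on $C_H(y^*)$. It also shows that at most $2\sum_ez(e)\le N/\epsilon$ links of $G'$ have a positive deficit.

Let every $Y^{*\eta}$ be the all-ones matrix. Then $\ell=0$ and $\sum_\eta S(Y^{*\eta})=2N|\cN|\ln2N\le\nu/100$. A link without deficit has $s_f\ge0$, so its exponents are at most $-2^{-7}\lambda\le-7\ln N$. Every link has $s_f\ge-1$, so its exponents are at most $\lambda/\epsilon$ and $\Phi_f\le c\lambda^3\epsilon^{-2}\le\epsilon^2$.

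\medskip\noindent{\bf (c)}
Apply (b) with $G'=G$, and compare $X$ with $X^*$ by (g1). Using $S\ge0$ and $\|\zeta\|_1\le\nu$, we get $\theta C_H(y)+\sum_f\Phi_f(X)\le\theta\beta^*+2\nu$. By (a), (g2) and (g3), $\theta C_H(y)\ge\theta\beta^*-2\nu$.

\medskip\noindent{\bf (d)}
Let $X_\tau=X+\tau(X'-X)$. Along this segment each exponent has first derivative at most $3\lambda/\epsilon$ in absolute value, and second derivative at most $8\lambda$. Since $\psi''\le\psi'\le\psi$, the second derivative of $\Phi_f(X_\tau)$ is $O(\lambda^2\epsilon^{-2})\Phi_f(X)$ for $\tau\le\epsilon/(3\lambda)$. By (c) and the convexity of $\Flin$,
\[
F(X_\tau)\le F(X)+\tau\big(\Flin(X')-F(X)\big)+\tau^2\epsilon^{-3}N .
\]
Take $\tau=\epsilon^6$. Then (g1) gives $\Flin(X')-F(X)\ge-3\epsilon^3N$.

\medskip\noindent{\bf (e)}
At any $X'$, the choice $\pi=4$ in~\eqref{eq:cap} makes every exponent at most its value at $X$. Hence $0\le\hat\Phi_f\le5\epsilon^{-2}\kappa_f$. Suppose the prices and the matrix entries change by at most $\gamma$. Adding $2\gamma+4\bar\eta\gamma\le4\gamma$ to $\pi$ compensates for this, so $\hat\Phi_f$ changes by at most $4\gamma\epsilon^{-2}\kappa_f$. By (c), $\sum_f\kappa_f\le5\nu$. By Chernoff bounds the sample therefore has $N\epsilon^{-O(1)}$ links outside $H$, and $\sum\kappa_f/p_f\le10\nu$ over them.

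Take $\gamma=\epsilon^{12}$. By the Johnson--Lindenstrauss lemma~\cite{JL}, any $2N$ unit vectors can be replaced by unit vectors in dimension $O(\gamma^{-2}\log N)$ while changing every inner product by at most $\gamma/2$. So $\cX$ has an entrywise $\gamma$-net of size at most $\exp(\epsilon^{-25}N)$. Moving to the net changes $\tilde F-\hat F$ by at most $60\gamma\epsilon^{-2}\nu\le\epsilon^9N/2$.

At a fixed point the random terms of $\tilde F$ are independent, lie in $[0,5\epsilon^{48}]$, and have total mean at most $25\epsilon^{-2}\nu$. They deviate from their mean by more than $\epsilon^9N/2$ with probability at most $2\exp(-\epsilon^{-27}N)$. A union bound over the net completes the proof.\qed

\section{Proof of Lemma~\ref{lem:rigid}}\label{sec:rigid}

We use the following form of the strong convexity of $S$. For Hermitian positive semidefinite $A$ and $A'$,
\begin{equation}\label{eq:js}
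\tfrac12S(A)+\tfrac12S(A')-S\big(\tfrac{A+A'}2\big)\ge\tfrac14\|A^{1/2}-A'^{1/2}\|_F^2 .
\end{equation}
To see this, let $M=(A+A')/2$. Expand in eigenbases of $A$ and $M$, and use the scalar inequality $x\ln(x/m)-x+m\ge(\sqrt x-\sqrt m)^2$. This gives $\tr(A\ln A-A\ln M-A+M)\ge\|A^{1/2}-M^{1/2}\|_F^2$. Average this with the same inequality for $A'$, and apply the triangle inequality.

Let $Z^\eta$ and $Z'^\eta$ be the square roots of $Y^\eta$ and $Y'^\eta$. Their rows are unit vectors, and $Y^\eta_{xx'}=\ip{Z^\eta_x}{Z^\eta_{x'}}$. Put $d=y'-y$, and $d_f=d_a+d_b$ for a link $f=ab$. Write $[r]=\min\{1,r^2\}$. Unprimed exponents and derivatives are taken at $X$.

\medskip\noindent{\bf The vectors move little.}
Write $\hat F(X')=\Flin(X')+\sum_fD_f$, where $D_f\ge0$ is the excess of $\hat\Phi_f$ over its linearization. Apply Lemma~\ref{lem:state}(d) at $X'$. Apply it also at the midpoint of $X$ and $X'$, together with~\eqref{eq:js}. We get
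\begin{equation}\label{eq:energy}
D\ge\epsilon^2N,\qquad \sum_fD_f\le D,\qquad \sum_\eta\|Z'^\eta-Z^\eta\|_F^2\le2D .
\end{equation}

\noindent{\bf Changing a slack costs energy.}
We claim that for every link and every scale,
\begin{equation}\label{eq:stiff}
c\,\psi''(t^\eta_f)\,[d_f/\eta]=O(D_f).
\end{equation}
Let $t=t^\eta_f$, let $t'$ be the exponent at $(s_f+d_f+\pi_f,\ell'_f)$, and let $\Delta=\ell'^\eta_f-\ell^\eta_f$. The quantity $D_f$ is the sum of two parts. One is the Bregman divergence of $\Phi$ between $(s_f,\ell_f)$ and $(s_f+d_f+\pi_f,\ell'_f)$. The other is $\pi_f$ times the difference between the cap and the flow at $X$. The flow is at most half of the cap, so~\eqref{eq:flow} bounds the second part from below by $c\psi''(t)\pi_f/\eta$. Keeping only scale $\eta$ in the first part,
\begin{align*}
D_f/c&\ge\big(\psi(t')-\psi(t)-\psi'(t)(t'-t)\big)+\lambda\psi'(t)\Delta^2+\psi''(t)\pi_f/\eta\\
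&\ge\psi''(t)\big(\tfrac16[t'-t]+\Delta^2+\pi_f/\eta\big).
\end{align*}
The last step uses that $\psi''\ge\psi''(t)/3$ within distance $1$ of $t$. Since $|d_f|/\eta\le|t'-t|+4|\Delta|+\pi_f/\eta$, the claim follows.

\medskip\noindent{\bf Overlapping vectors move their prices together.}
Fix a scale $\eta$ and drop it from $Y$ and $Z$. Define $\chi(a^+)=d_a/\eta$ and $\chi(a^-)=-d_a/\eta$, so that $\chi(a^+)-\chi(b^-)=d_f/\eta$ for $f=ab$. For each index $x$ put
\[
q^\eta_x=\sum_{x'}Z_{xx'}^2\,[\chi(x)-\chi(x')].
\]
We claim that
\begin{equation}\label{eq:q}
\sum_xq^\eta_x=O(\lambda^2D).
\end{equation}
For $\tau\in[0,1]$ let $U$ be the diagonal matrix with entries $\exp(\sqrt{-1}\,\tau\chi(x))$, and let $Y''=\frac12(UYU^*+U^*YU)$. Then $Y''_{xx'}=Y_{xx'}\cos(\tau(\chi(x)-\chi(x')))$, so $Y''$ is real, positive semidefinite and has unit diagonal. Both $UYU^*$ and $U^*YU$ have the spectrum of $Y$. So~\eqref{eq:js} gives
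\[
S(Y)-S(Y'')\ge\sum_{x,x'}Z_{xx'}^2\sin^2\big(\tau(\chi(x)-\chi(x'))\big).
\]
The average of $\sin^2(\tau r)$ over $\tau\in[0,1]$ is $\frac12(1-\frac{\sin2r}{2r})\ge\frac14[r]$. So the right side averages at least $\frac14\sum_xq^\eta_x$.

For an upper bound, apply Lemma~\ref{lem:state}(d) to the point obtained from $X$ by replacing $Y$ with $Y''$. The derivative of $\Phi$ in $\ell^\eta$ lies in $[0,4c\lambda\psi'(t^\eta_f)]$, and $\ell^\eta_f$ increases by at most $1-\cos(\tau d_f/\eta)\le2[d_f/\eta]$. Hence
\[
S(Y)-S(Y'')\le8\lambda\sum_fc\,\psi'(t^\eta_f)\,[d_f/\eta]+\epsilon^2N .
\]
It remains to replace $\psi'$ by $\psi''$. They agree unless $t^\eta_f>0$. In that case $f\in H$, $\psi''=1$ and $t^\eta_f\le5\lambda+(\lambda/\epsilon)(-s_f-\epsilon)_+$. By the definition of $C_H$ and Lemma~\ref{lem:state}(c), $\sum_{f\in H}(-s_f-\epsilon)_+\le C_H(y)/\epsilon\le3\nu/\epsilon$. Therefore
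\[
\sum_fc\,\psi'(t^\eta_f)[d_f/\eta]\le6\lambda\sum_fc\,\psi''(t^\eta_f)[d_f/\eta]+3c\lambda\nu/\epsilon^2=O(\lambda D),
\]
by~\eqref{eq:stiff} and~\eqref{eq:energy}. This proves~\eqref{eq:q}.

\medskip\noindent{\bf The exceptional units.}
Call a unit \emph{exceptional} if, for some scale $\eta$ and one of its two copies $x$, we have $\|Z'^\eta_x-Z^\eta_x\|>\alpha$ or $q^\eta_x>\alpha^2$. By~\eqref{eq:energy} and~\eqref{eq:q} there are $O(|\cN|\lambda^2D/\alpha^2)=O(\lambda^5D)$ exceptional units. Let $f=ab\notin H$ have no exceptional unit, and write $s=s_f(y)$. We show that $\pi_f=0$. Note first that $|\ell'^\eta_f-\ell^\eta_f|\le2\alpha$ at every scale.

Suppose some scale has $s\le2^{-7}\eta$, and let $\eta$ be the smallest. Since $t^\eta_f<0$, we have $\ell^\eta_f<\frac18$. Consider the probability vectors $((Z^\eta_{a^+x})^2)_x$ and $((Z^\eta_{b^-x})^2)_x$. By Cauchy--Schwarz their $\ell_1$ distance is at most $2(2\ell^\eta_f)^{1/2}\le1$. So their pointwise minimum has mass at least $\frac12$. For every $x$,
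\[
[d_f/\eta]\le2[\chi(a^+)-\chi(x)]+2[\chi(b^-)-\chi(x)].
\]
Summing against the pointwise minimum gives $[d_f/\eta]\le4(q^\eta_{a^+}+q^\eta_{b^-})\le8\alpha^2$, and so $|d_f|\le3\alpha\eta$. If no scale has $s\le2^{-7}\eta$, then $|d_f|\le2\delta\le2\alpha\bar\eta$. In both cases
\[
|d_f|\le3\alpha\max\{\epsilon,256s\}.
\]

Now consider any scale $\eta$ and move from $X$ to $X'$. If $s\le10\eta$, the exponent rises by at most $\lambda(8\alpha+7680\alpha)\le1$. If $s>10\eta$, the new slack is at least $s/2>5\eta$, and the new exponent is at most $-\lambda$. Thus $\Phi_f(X')\le3\Phi_f(X)+c\lambda\exp(-\lambda)\le3\kappa_f$. By~\eqref{eq:flow} the flow at $X'$ is below the cap, so $\pi_f=0$.

Finally, for any $f\notin H$, the choice $\pi=2\delta+4\bar\eta$ makes every exponent at most its value at $X$. The flow is then below the cap, so $\pi_f\le2\delta+4\bar\eta=O(\lambda\delta)$.\qed

\section{Proof of Lemma~\ref{lem:kernel}}\label{sec:kernel}

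Find a maximal matching in each weight class $(2^{k-1},2^k]$. This takes $O(\log n)$ rounds and $n\polylog n$ space~\cite{LMSV,AGM}. Let $\tau_v$ be the largest $2^k$ for which $v$ is matched, or $0$ if there is none. Then $w_{uv}\le\max\{\tau_u,\tau_v\}$ and $\sum_v\tau_v=O(\beta^*\log n)$.

Let $\cA$ be the bipartite graph with a copy of $V$ as \emph{buyers} and a copy of $V$ as \emph{items}. For each edge $uv$ with $w_{uv}>\tau_v$, buyer $u$ is joined to item $v$ with weight $w_{uv}-\tau_v$. In that case $\tau_u\ge w_{uv}>\tau_v$. Unfold $\cA$ as in Definition~\ref{def:links}, with $\tau_u$ units for buyer $u$ and $W$ units for each item. Choose $h=O(\log n)$ so that there are at most $2^{h-1}$ units.

\medskip\noindent{\bf Levels.}
Each item unit has a level, initially $0$. Each buyer unit divides a mass of $1$ among its links, if it has any, in proportion to $2^{-\text{level}}$ of their item units. The \emph{load} of an item unit is the mass it receives. Repeat the following $h^2+1$ times, using two rounds of counters each time: raise by one the level of every item unit with load above $1/20$.

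In one repetition, the load of a raised unit does not increase and at most halves. The load of any other unit does not decrease and at most doubles. Allowing for the rounding of the counters, at the end:
\begin{itemize}\itemsep0pt
\item every unit of positive level has load at least $1/50$;
\item every unit of level at most $h^2$ has load at most $1/8$.
\end{itemize}
Let $r_u$ count the units of buyer $u$ that have a link to level $0$; one more round of counters finds these. Let $\sigma_v$ be $\tau_v$ plus the number of units of item $v$ of positive level. Then $\sum_v\sigma_v\le51\sum_v\tau_v$. Each link from buyer $u$ to item $v$ has a unit counted by $r_u$ or by $\sigma_v-\tau_v$. So $w_{uv}\le r_u+\sigma_v$ for both orders of every edge, which proves (i).

\medskip\noindent{\bf Expansion.}
Sample each link independently with probability $100h$ times its mass, capped at $1$. Let $E_0$ be the set of edges with a sampled link. With high probability the following holds for all $l\le h^2-h$.
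\begin{quote}
$(*)$ If every unit in a set $S$ of buyer units has a link to level at most $l$, then sampled links join $S$ to at least $2|S|$ item units of level at most $l+h$.
\end{quote}
Indeed, each unit of $S$ sends at least half of its mass to levels at most $l+h$. Any set $R$ of fewer than $2|S|$ item units at these levels receives at most $|S|/4$. So links of total mass at least $|S|/4$ go from $S$ to these levels and avoid $R$. None of them is sampled with probability at most $\exp(-25h|S|)$. For each size of $S$ there are at most $2^{3h|S|}$ pairs $(S,R)$, so a union bound proves $(*)$.

\medskip\noindent{\bf Prices.}
Let $G'$ contain $E_0$, and let $\cA'$ be the corresponding subgraph of $\cA$. Take a maximum matching of the links of $\cA'$. Let $S^*$ be the set of buyer units reachable by alternating paths from unmatched buyer units. Every neighbor of $S^*$ in $\cA'$ is matched into $S^*$.

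No unit of $S^*$ has a link in $\cA$ to level $0$. Otherwise, start from that unit, and repeatedly apply $(*)$ and pass to the matched partners. After $h$ steps we would have $2^h$ buyer units, which is impossible.

By K\H{o}nig's theorem, the buyer units outside $S^*$ and the neighbors of $S^*$ form a minimum cover of the links of $\cA'$. Let $r^*_u$ and $q_v$ count the units of buyer $u$ and of item $v$ in this cover. Then $r_u\le r^*_u\le\tau_u$, and $(r^*,q)$ is a feasible dual for weighted matching in $\cA'$. It is optimal: any integral dual gives a cover of the links of the same size, by taking that many initial units of each vertex~\cite{KLST}. Put $\sigma^*=\tau+q$. For both orders of every edge of $G'$,
\[
w_{uv}\le r^*_u+\sigma^*_v .
\]
Let $\mu$ be an optimal assignment of buyers to items in $\cA'$. By complementary slackness, every $u$ with $r^*_u>0$ is assigned, and equality holds above for $v=\mu(u)$.

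\medskip\noindent{\bf Exchange.}
For a matching $M$ of $G'$, let $\mathrm{val}(M)=w(M)+\sum_{u\notin V(M)}r^*_u$. Since $0\le r\le r^*$,
\[
\OPT_w(G')\le\sum_vr_v+\OPT_{w'}(G')\le\max_M\mathrm{val}(M).
\]
Among the maximizers, choose $M$ to maximize the sum of $\tau_u$ over those $u$ with $\{u,\mu(u)\}\in M$. Suppose some unmatched $u$ has $r^*_u>0$, and let $v=\mu(u)$. Add $uv$ to $M$, removing the edge at $v$ if there is one.

If $v$ was unmatched, the value changes by $\sigma^*_v-r^*_v\ge0$. If $v$ was matched to $u'$, it changes by $\sigma^*_v+r^*_{u'}-w_{u'v}\ge0$. The secondary sum gains $\tau_u$. Since $\mu$ is injective, it loses at most $\tau_v<\tau_u$. This contradicts the choice of $M$. Hence $\mathrm{val}(M)=w(M)\le\OPT_w(G')$, which proves (ii).\qed

{\small
\begin{thebibliography}{99}\itemsep0pt
\bibitem{AZM} S. Agrawal, M. Zadimoghaddam, V. Mirrokni. Proportional allocation: simple, distributed, and diverse matching with high entropy. ICML 2018.
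\bibitem{AG} K. J. Ahn, S. Guha. Access to data and number of iterations: dual primal algorithms for maximum matching under resource constraints. ACM Trans. Parallel Comput. 4(4), 2018.
\bibitem{AGM} K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
\bibitem{ALO} Z. Allen-Zhu, Z. Liao, L. Orecchia. Spectral sparsification and regret minimization beyond matrix multiplicative updates. STOC 2015.
\bibitem{Assadi} S. Assadi. A simple $(1-\epsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. TheoretiCS 4, 2025.
\bibitem{ABKNS} S. Assadi, S. Behnezhad, C. Konrad, K. K. Naidu, J. Sundaresan. Settling the pass complexity of approximate matchings in dynamic graph streams. SODA 2025.
\bibitem{AJJST} S. Assadi, A. Jambulapati, Y. Jin, A. Sidford, K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. SODA 2022.
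\bibitem{ALT} S. Assadi, S. C. Liu, R. E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. SOSA 2021.
\bibitem{AS} S. Assadi, J. Sundaresan. Hidden permutations to the rescue: multi-pass streaming lower bounds for approximate matchings. FOCS 2023.
\bibitem{BCDLST} A. Bernstein, J. Chen, A. Dudeja, Z. Langley, A. Sidford, T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. SODA 2025.
\bibitem{BDL} A. Bernstein, A. Dudeja, Z. Langley. A framework for dynamic matching in weighted graphs. STOC 2021.
\bibitem{Chen} J. Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: a unified framework. arXiv:2611.02105, 2026.
\bibitem{CLMMOS} A. Czumaj, J. \L\k{a}cki, A. M\k{a}dry, S. Mitrovi\'c, K. Onak, P. Sankowski. Round compression for parallel matching algorithms. STOC 2018.
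\bibitem{GGKMR} M. Ghaffari, T. Gouleakis, C. Konrad, S. Mitrovi\'c, R. Rubinfeld. Improved massively parallel computation algorithms for MIS, matching, and vertex cover. PODC 2018.
\bibitem{JL} W. B. Johnson, J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. Contemp. Math. 26, 1984.
\bibitem{KLST} M.-Y. Kao, T.-W. Lam, W.-K. Sung, H.-F. Ting. A decomposition theorem for maximum weight bipartite matchings. SIAM J. Comput. 31(1), 2001.
\bibitem{LMSV} S. Lattanzi, B. Moseley, S. Suri, S. Vassilvitskii. Filtering: a method for solving graph problems in MapReduce. SPAA 2011.
\bibitem{LeeS} Y. T. Lee, A. Sidford. Path finding methods for linear programming. FOCS 2014.
\bibitem{LSZZZ} S. C. Liu, Z. Song, H. Zhang, L. Zhang, T. Zhou. Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. arXiv:2009.06106.
\bibitem{LNNS} Y. P. Liu, K. Naidu, H.-A. Nguyen, J. Sundaresan. An unconditional space-approximation lower bound for semi-streaming matching. arXiv:2610.36577, 2026.
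\bibitem{LiuS} Y. P. Liu, A. Sidford. Faster energy maximization for faster maximum flow. STOC 2020.
\bibitem{Madry} A. M\k{a}dry. Navigating central path with electrical flows: from flows to matchings, and back. FOCS 2013.
\bibitem{Nesterov} Y. Nesterov. Smooth minimization of non-smooth functions. Math. Program. 103(1), 2005.
\bibitem{Schrijver} A. Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem{Terao} T. Terao. Improved pass complexity for semi-streaming matching in general graphs via budgeted price approach. arXiv:2610.22718, 2026.
\end{thebibliography}}

\end{document}
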